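\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\crit}{crit}

\begin{document}
\title{On the limits of generic hugeness below $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kunen and Foreman collapsed the critical sequences of huge and 2-huge embeddings onto consecutive $\aleph_n$'s, in such a way that the embeddings lift generically. It is a long-standing problem whether the same can be done with 3-huge embeddings, and ultimately with rank-into-rank embeddings. We prove that it cannot. No forcing lifts a 3-huge embedding while making its critical sequence consecutive, and no forcing lifts an I3 embedding $V_\lambda \to V_\lambda$ while making $\lambda$ into a strong limit $\aleph_\omega$. The same ideas give Kunen-style inconsistencies for generic embeddings of any origin. ZFC refutes generic 3-huge embeddings with critical sequence $\kappa,\kappa^+,\kappa^{++},\kappa^{+3}$ that preserve the stationary subsets of the last three cardinals. For proper forcing, the corresponding statement holds of 4-huge embeddings with any critical sequence below $\aleph_\omega$. These results apply to the I3 towers of Cox and to the generic I0 axiom of Dimonte.
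\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Building on Kunen's collapse of a huge cardinal \cite{KunenSat}, Foreman obtained Chang's Conjecture for triples as follows.

\begin{theorem}[Foreman~\cite{Foreman82}]\label{thm_Foreman}
Given a 2-huge embedding with critical sequence $\kappa_0<\kappa_1<\kappa_2$, there is a forcing extension in which these cardinals are $\aleph_1,\aleph_2,\aleph_3$, and to which the embedding generically lifts. In that extension $(\aleph_3,\aleph_2,\aleph_1) \twoheadrightarrow (\aleph_2,\aleph_1,\aleph_0)$.
\end{theorem}

The lifted map is a \emph{generic 2-huge embedding}. In general, an embedding $j: V \to M$ in a forcing extension is $n$-huge if $j[\kappa_n] \in M$, where $\kappa_0 = \crit(j)$ and $\kappa_{i+1} = j(\kappa_i)$. Foreman~\cite{ForemanHandbook} classifies generic large cardinal axioms by three parameters: where the ordinals are sent, how closed $M$ is, and what kind of forcing adds $j$.

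Theorem \ref{thm_Foreman} dates from 1982 and has resisted extension to $n=3$; see \cite{Dimonte} and \cite{EskewShioya}. Much of the interest in extending it comes from the hope of treating all $n$ at once, and so turning a rank-into-rank embedding into a proof that $\aleph_\omega$ can be J\'onsson. Cox~\cite{Cox} showed that generic embeddings of this shape are unavoidable: if $2^\omega<\aleph_\omega$, then $\aleph_\omega$ is J\'onsson exactly when some \emph{I3 tower} of height $\aleph_\omega$ decides its critical sequence and is a canonical projection of the nonstationary ideal. Generic ultrapowers by such a tower are $n$-huge for every $n$. Dimonte~\cite{Dimonte} studied a stronger axiom, \emph{generic I0 at $\aleph_\omega$}. We are concerned with the following question.

\begin{question}\label{q_Main}
Can generic $n$-huge embeddings with $n \ge 3$ and critical sequence below $\aleph_\omega$ be obtained by lifting? Can they be added by forcings that preserve stationary sets?
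\end{question}

We give four negative answers, all in ZFC:
\begin{enumerate}
 \item Theorem \ref{thm_Foreman} is optimal. A 3-huge embedding never lifts to an extension in which $\kappa_0,\kappa_1,\kappa_2,\kappa_3$ are consecutive cardinals. Nothing is assumed about the forcing. See Section \ref{sec_Lifting}.
 \item If an I3 embedding $V_\lambda \to V_\lambda$ lifts to an extension in which $\lambda$ is a strong limit cardinal, then $\lambda = \aleph_\lambda$ there. So $\lambda$ cannot become a strong limit $\aleph_\omega$, no matter how many cardinals are kept between the terms of the critical sequence. See Section \ref{sec_Lifting}.
 \item A forcing that adds a 3-huge embedding with critical sequence $\kappa,\kappa^+,\kappa^{++},\kappa^{+3}$ must destroy a stationary subset of $\kappa^+$, $\kappa^{++}$ or $\kappa^{+3}$. It also cannot be proper. Here the embedding need not be a lift, and $\kappa=\omega_1$ is allowed. See Section \ref{sec_Three}.
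 \item No proper forcing adds a 4-huge embedding with $\kappa_4<\kappa_0^{+\omega}$ while preserving the stationary subsets of $\kappa_1,\kappa_2,\kappa_3$. In particular there is no generic I3 embedding at $\aleph_\omega$ of this kind. See Section \ref{sec_Four}.
\end{enumerate}
These theorems do not refute Chang's Conjecture for quadruples, nor the J\'onsson property of $\aleph_\omega$. They rule out the expected route to these statements, together with the strengthenings of them that come from well-behaved forcings.

The closest earlier results concern \emph{minimal} generic hugeness, where the forcing is the collapse of the critical point. Woodin showed that $\omega_1$ cannot be minimally generically 3-huge if $\omega_3$ is minimally generically huge. Eskew \cite{EskewAxioms,EskewIncomp} strengthened this, eventually showing that two adjacent successor cardinals cannot both be minimally generically huge. Those arguments play two axioms against each other, whereas (3) and (4) refute a single one. Limitations on particular lifting strategies appear in \cite{EskewIncomp} and in Cox--Eskew~\cite{CoxEskew}. Generic forms of Kunen's inconsistency theorem \cite{KunenInc} are studied by Hamkins--Kirmayer--Perlmutter~\cite{HKP}; they work above the whole critical sequence, while we use only its first few terms.

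The main idea is that, under our hypotheses, the ordinals of one Chang structure form an element of the transitive collapse of another. This allows us to apply one collapse map to another, as one applies a rank-into-rank embedding to itself (see Laver~\cite{Laver}). The outcome is a transitive model with an extra cardinal between $\kappa_0$ and $\kappa_1$. A third Chang structure then has too few cofinalities among its limit points to accommodate such models.

We follow the notation of Jech~\cite{Jech}. When we say that a set is \textbf{stationary in} an ordinal $\delta$, this includes the assertion that $\cf(\delta)>\omega$. We write $\cof^N(\tau)$ for the ordinals that have cofinality $\tau$ in $N$. The letter $\theta$ always denotes a regular uncountable cardinal. For $X \prec H_\theta$, the map $\sigma_X: H_X \to H_\theta$ is the inverse of the transitive collapse of $X$.

\section{Reflecting structures}\label{sec_Structures}

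We first translate generic embeddings into stationary sets. By a \textbf{model} we mean a transitive set that is elementarily equivalent to some $(H_\theta,\in)$. Each $H_X$ is a model, and so is $\sigma_X^{-1}(N)$ for every model $N \in X$. Throughout, $\vec\kappa = \langle \kappa_0,\dots,\kappa_n\rangle$ is an increasing sequence of regular uncountable cardinals with $n \ge 1$.

\begin{definition}
A structure $X \prec H_\theta$ has \textbf{type $\boldsymbol{\vec\kappa}$} iff $\vec\kappa \in X$, $X \cap \kappa_0 \in \kappa_0$, and $\otp(X \cap \kappa_{i+1}) = \kappa_i$ for all $i<n$.
\end{definition}

For such an $X$, the map $\sigma_X$ sends its critical point $X \cap \kappa_0$ to $\kappa_0$, and sends $\kappa_i$ to $\kappa_{i+1}$.

\begin{definition}\label{def_Correct}
Let $N$ be a model and $\kappa \in N$ an ordinal.
\begin{itemize}
 \item $N$ is \textbf{correct at $\boldsymbol\kappa$} iff every set that $N$ believes to be stationary in $\kappa$ is stationary in $\kappa$.
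 \item $N$ is \textbf{$\boldsymbol\omega$-correct up to $\boldsymbol\kappa$} iff for all $\delta \le \kappa$, every subset of $\delta \cap \cof^N(\omega)$ that $N$ believes to be stationary in $\delta$ is stationary in $\delta$.
\end{itemize}
Let $X$ have type $\vec\kappa$. For $1 \le i \le n$, we say that $X$ \textbf{reflects at $\boldsymbol{\kappa_i}$} iff $H_X$ is correct at $\kappa_{i-1}$. We say that $X$ is \textbf{$\boldsymbol\omega$-reflecting} iff $H_X$ is $\omega$-correct up to $\kappa_{n-1}$.
\end{definition}

These are forms of diagonal stationary reflection, in the spirit of \cite{CoxDRP}. We use three easy remarks without comment. A stationary set that belongs to $N$ is stationary in the sense of $N$. If $N$ is correct at $\cf^N(\delta)$, then it is correct at $\delta$. If $N$ is $\omega$-correct up to $\kappa$, then $N$ and $V$ agree on which ordinals $\le\kappa$ have cofinality $\omega$.

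\begin{convention}\label{conv_Stationary}
The properties of $X$ that we consider depend only on $X \cap H_{\kappa_n^+}$. We say that there are \textbf{stationarily many} structures with such a property iff the set of $X \prec H_{\kappa_n^+}$ having it is stationary. Equivalently, for every set $p$ and all large enough $\theta$, some $X \prec H_\theta$ with $p \in X$ has the property.
\end{convention}

\begin{definition}\label{def_Generic}
Suppose that in a generic extension of $V$ there is an elementary embedding $j$ from $V$ into a structure $M$ whose wellfounded part is transitive. We call $j$ a \textbf{generic $\boldsymbol n$-huge embedding} iff $\kappa_0 = \crit(j)$ and the ordinals $\kappa_{i+1} = j(\kappa_i)$, $i<n$, lie in the wellfounded part of $M$, and $j[\kappa_n] \in M$.\footnote{For illfounded $M$, this means that some element of $M$ has exactly the $j(\xi)$, $\xi<\kappa_n$, as its members.} We also allow the domain of $j$ to be $H_\lambda$ for a strong limit cardinal $\lambda>\kappa_n$. We say that:
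\begin{itemize}
 \item $j$ \textbf{preserves stationarity at $\boldsymbol{\kappa_i}$} iff every subset of $\kappa_i$ that is stationary in $V$ is stationary in $M$;
 \item $j$ \textbf{preserves $\boldsymbol\omega$-stationarity} iff for all $\delta \le \kappa_n$, every subset of $\delta \cap \cof^V(\omega)$ that is stationary in $\delta$ according to $V$ remains so in $M$.
\end{itemize}
\end{definition}

Every $A \subseteq \kappa_n$ from $V$ can be computed from $j(A)$ and $j[\kappa_n]$, so it belongs to $M$. Hence the definition makes sense, and by induction each $\kappa_i$ is regular in $V$. If the forcing preserves stationary subsets of $\kappa_i$, then $j$ preserves stationarity at $\kappa_i$. If the forcing is proper, then $j$ preserves $\omega$-stationarity.

\begin{lemma}\label{lem_Translate}
If $j$ is a generic $n$-huge embedding with critical sequence $\vec\kappa$, then there are stationarily many $X$ of type $\vec\kappa$ such that:
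\begin{enumerate}
 \item $X$ reflects at each $\kappa_i$, $1 \le i \le n$, at which $j$ preserves stationarity;
 \item $X$ is $\omega$-reflecting, provided that $j$ preserves $\omega$-stationarity.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak A$ expand $(H_{\kappa_n^+},\in)$ in a countable language. Choose a transitive $Q \prec \mathfrak A$ with $\vec\kappa \in Q$ and a surjection $h: \kappa_n \to Q$. Then $j[Q]$ is the image of $j[\kappa_n]$ under $j(h)$, so it belongs to $M$. There it is an elementary substructure of $j(\mathfrak A)$ with transitive collapse $Q$. Its type is $j(\vec\kappa)$, because
\[
j[Q] \cap j(\kappa_0) = \kappa_0 \quad\text{and}\quad \otp\big(j[Q] \cap j(\kappa_{i+1})\big) = \kappa_{i+1} = j(\kappa_i).
\]
Since $Q$ agrees with $V$ about stationarity, $M$ believes that $Q$ is correct at $\kappa_i$ in the situation of (1), and $\omega$-correct up to $\kappa_n$ in the situation of (2). By elementarity of $j$, the structure $\mathfrak A$ has an elementary substructure as required.
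\end{proof}

We need two facts about limit points. Note that every limit point of $X$ below $\sup(X \cap \kappa_i)$ has the form $\sup(X \cap \gamma)$ for a limit ordinal $\gamma \in X \cap \kappa_i$.

\begin{fact}\label{fact_Cof}
Suppose $X \prec H_\theta$, $N \in X$ is a model, $\gamma \in X \cap N$ is a limit ordinal, and $\nu = \cf^N(\gamma)$. Then $\sup(X \cap \gamma)$ and $\sup(X \cap \nu)$ have the same cofinality in $N$.
\end{fact}
\begin{proof}
Take an increasing cofinal map $c: \nu \to \gamma$ in $X \cap N$. It maps $\sup(X \cap \nu)$ cofinally into $\sup(X \cap \gamma)$.
\end{proof}

\begin{fact}\label{fact_Closed}
An $\omega$-reflecting $X$ of type $\vec\kappa$ contains all of its limit points of cofinality $\omega$ below $\kappa_n$.
\end{fact}
\begin{proof}
Let $\varepsilon$ be such a point. Then $\bar\varepsilon = \otp(X \cap \varepsilon) \le \kappa_{n-1}$ has cofinality $\omega$ in $V$, and hence in $H_X$. So $\sigma_X$ is continuous at $\bar\varepsilon$, and $\varepsilon = \sigma_X(\bar\varepsilon)$.
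\end{proof}

\section{Moving the critical point}\label{sec_Shift}

The next lemma shows that a sufficiently correct model belonging to $X$ can reconstruct the ordinals of $X$. It adapts the stationary set proof of Solovay's lemma, which recovers $j[\lambda]$ from its supremum; see \cite{Solovay} and \cite[Section 4.4]{Goldberg}.

\begin{lemma}\label{lem_Solovay}
Let $X$ have type $\vec\kappa$, let $1 \le m \le n$, and put $\delta = \sup(X \cap \kappa_m)$. Let $N \in X$ be a model with $\kappa_m \in N$, and let $\tau < X \cap \kappa_0$ be an infinite regular cardinal of $N$. Assume that:
\begin{enumerate}
 \item\label{item_closed} every limit point of $X$ in $\delta \cap \cof^N(\tau)$ belongs to $X$;
 \item\label{item_Ncorrect} every subset of $\cof^N(\tau)$ that $N$ believes to be stationary in $\kappa_m$, or in $\delta$, really is so;
 \item\label{item_Xreflects} if $S \in X$ is a stationary subset of $\kappa_m \cap \cof^N(\tau)$, then $\sigma_X^{-1}(S)$ is stationary in $\kappa_{m-1}$.
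\end{enumerate}
Then $X \cap \kappa_m \in N$.
\end{lemma}
\begin{proof}
Choose $f: \kappa_m \cap \cof^N(\tau) \to \kappa_m$ in $X \cap N$ such that $N$ believes each fiber $S_\xi = f^{-1}[\{\xi\}]$, $\xi<\kappa_m$, to be stationary. It is enough to show that
\[
X \cap \kappa_m = \{ \xi<\kappa_m \ : \ N \models \text{``$S_\xi \cap \delta$ is stationary in $\delta$''} \}.
\]

Let $\xi \in X \cap \kappa_m$. By \eqref{item_Ncorrect} and \eqref{item_Xreflects}, the set $\bar S = \sigma_X^{-1}(S_\xi)$ is stationary in $\kappa_{m-1}$. The members of $S_\xi$ have cofinality at most $\tau<\crit(\sigma_X)$, so $\sigma_X$ is continuous at every member of $\bar S$. Thus the continuous cofinal map $\eta \mapsto \sup\sigma_X[\eta]$ from $\kappa_{m-1}$ to $\delta$ sends $\bar S$ into $S_\xi$. It follows that $S_\xi \cap \delta$ is stationary in $\delta$, both in $V$ and in $N$.

Conversely, suppose $N$ believes that $S_\xi \cap \delta$ is stationary in $\delta$. By \eqref{item_Ncorrect} it contains a limit point $\varepsilon$ of $X$. By \eqref{item_closed} we have $\varepsilon \in X$, and so $\xi = f(\varepsilon) \in X$.
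\end{proof}

Taking $\tau=\omega$ and using Fact \ref{fact_Closed}, we get:

\begin{corollary}\label{cor_Amenable}
If $X$ is $\omega$-reflecting of type $\vec\kappa$, $1 \le m \le n$, and $N \in X$ is a model that is $\omega$-correct up to $\kappa_m$, then $X \cap \kappa_m \in N$.
\end{corollary}

\begin{observation}\label{obs_Pullback}
Suppose $X$ has type $\vec\kappa$, $1 \le m \le n$, $N \in X$ is a model, and $X \cap \kappa_m \in N$. Then every subset of $\kappa_{m-1} \times \kappa_{m-1}$ that belongs to $\sigma_X^{-1}(N)$ also belongs to $N$.
\end{observation}
\begin{proof}
Such a set $A$ is the preimage of $\sigma_X(A) \in N$ under $\sigma_X \restriction \kappa_{m-1}$. This map is the increasing enumeration of $X \cap \kappa_m$, so it is in $N$.
\end{proof}

We now apply one structure to another. In the notation of the lemma below, the resulting map $\sigma_Y \restriction \kappa_{n-1}$ is $\sigma_0(\sigma_1 \restriction \kappa_{n-2})$.

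\begin{lemma}\label{lem_Shift}
Let $n \ge 2$, and let $\mathfrak A = (H_\theta,\in,\lhd,\vec\kappa,p)$, where $\lhd$ is a wellorder and $\vec\kappa,p \in H_\theta$ are constants. Suppose $X_0$ and $X_1$ have type $\vec\kappa$, with $\mathfrak A \in X_0$ and $\mathfrak A, X_0 \in X_1$. Write $\sigma_l$ for $\sigma_{X_l}$. If
\[
X_1 \cap \kappa_{n-1} \in H_{X_0},
\]
then there is $Y \prec \mathfrak A$ of type $\langle\kappa_1,\dots,\kappa_n\rangle$ with the following properties.
\begin{enumerate}
 \item\label{item_ShiftOmega} If $X_0$ and $X_1$ are $\omega$-reflecting, then so is $Y$.
 \item\label{item_ShiftReflect} If $1 \le i<n$, $X_1$ reflects at $\kappa_i$, and $X_0$ reflects at $\kappa_{i+1}$, then $Y$ reflects at $\kappa_{i+1}$.
 \item\label{item_ShiftRank} If $R$ is a transitive set of cardinality $\kappa_n$ that is definable in $\mathfrak A$, then $\sigma_Y^{-1}(R) = \sigma_0\big(\sigma_1^{-1}(\sigma_0^{-1}(R))\big)$.
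\end{enumerate}
\end{lemma}
\begin{proof}
Let $W = H_{X_0}$ and $\bar{\mathfrak A} = \sigma_0^{-1}(\mathfrak A)$; both belong to $X_1$. Let $Z$ be the Skolem hull of $X_1 \cap \kappa_{n-1}$ in $\bar{\mathfrak A}$. Then $Z \in W$ by hypothesis, and $Z \subseteq X_1$ because $\bar{\mathfrak A} \in X_1$. In particular
\begin{equation}\label{eq_SameOrdinals}
Z \cap \kappa_{n-1} = X_1 \cap \kappa_{n-1}.
\end{equation}
The cardinals $\kappa_0,\dots,\kappa_{n-1}$ are terms of $\sigma_0^{-1}(\vec\kappa)$, so they lie in $Z$. Thus $W$ believes that $Z$ has type $\langle\kappa_0,\dots,\kappa_{n-1}\rangle$. Therefore $Y := \sigma_0(Z)$ is an elementary substructure of $\mathfrak A$ of type $\langle\kappa_1,\dots,\kappa_n\rangle$.

For \eqref{item_ShiftOmega} and \eqref{item_ShiftReflect}, it suffices to check in $W$ that $Z$ is $\omega$-reflecting, respectively reflects at $\kappa_i$. Let $S,\delta \in Z$, where $W$ believes that $S$ is stationary in $\delta$. In the first case assume $\delta \le \kappa_{n-1}$ and $S \subseteq \cof^W(\omega)$; in the second assume $\delta = \kappa_i$. The hypothesis on $X_0$ implies that $S$ is really stationary. The hypothesis on $X_1$ then implies that $\sigma_1^{-1}(S)$ is stationary in $\sigma_1^{-1}(\delta)$. By \eqref{eq_SameOrdinals}, this says that $\sigma_Z^{-1}(S)$ is stationary in $\sigma_Z^{-1}(\delta)$. That statement passes down to $W$, as required.

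For \eqref{item_ShiftRank}, let $\bar R = \sigma_0^{-1}(R)$. There is a bijection from $\kappa_{n-1}$ onto $\bar R$ in $Z$, so \eqref{eq_SameOrdinals} gives $Z \cap \bar R = X_1 \cap \bar R$. Since $\bar R$ is transitive, $\sigma_Z^{-1}(\bar R) = \sigma_1^{-1}(\bar R)$. Now apply $\sigma_0$.
\end{proof}

\begin{corollary}\label{cor_Shift}
Let $n \ge 2$. If there are stationarily many $\omega$-reflecting structures of type $\vec\kappa$, then there are stationarily many $\omega$-reflecting structures of type $\langle\kappa_1,\dots,\kappa_n\rangle$. If $n \ge 3$ and the former can be taken to reflect at $\kappa_1,\kappa_2,\kappa_3$, then the latter can be taken to reflect at $\kappa_2$ and $\kappa_3$.
\end{corollary}
\begin{proof}
Given $\mathfrak A$, choose $X_0$ and then $X_1$ as in Lemma \ref{lem_Shift} from the given stationary family. The model $H_{X_0}$ is $\omega$-correct up to $\kappa_{n-1}$, so it contains $X_1 \cap \kappa_{n-1}$ by Corollary \ref{cor_Amenable}.
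\end{proof}

\section{Generic 3-huge embeddings}\label{sec_Three}

Chang's Conjecture for three consecutive cardinals is incompatible with even one reflecting structure at the next level up.

\begin{lemma}\label{lem_Adjacent}
Let $\kappa_0,\kappa_1,\kappa_2,\kappa_3$ be consecutive. If there are stationarily many structures of type $\langle\kappa_0,\kappa_1,\kappa_2\rangle$, then no $Y$ of type $\langle\kappa_1,\kappa_2,\kappa_3\rangle$ reflects at $\kappa_2$.
\end{lemma}
\begin{proof}
Suppose $Y$ does, and let $N = H_Y$ and $\beta = Y \cap \kappa_1$. Then $N$ is correct at $\kappa_1$, and
\[
\kappa_0<\beta<\kappa_1<\kappa_2
\]
are consecutive cardinals of $N$. Choose $X$ of type $\langle\kappa_0,\kappa_1,\kappa_2\rangle$ with $N,\beta \in X$. Note that $|X \cap \beta|<\kappa_0$.

We first check that $X \cap \beta$ is bounded in $\beta$, by an argument of Shelah (see \cite[Chapter 23]{Jech}). Let $\langle A_\xi : \xi<\kappa_1\rangle \in X \cap N$ be a sequence of unbounded subsets of $\beta$ with pairwise bounded intersections. The ordinal $\zeta = \sup(X \cap \kappa_1)$ has size $\beta$ in $N$, and $\beta$ is regular there. So there is $g: \zeta \to \beta$ such that the sets $A_\xi \setminus g(\xi)$ are pairwise disjoint. If $X \cap \beta$ were cofinal in $\beta$, then $X$ would meet $A_\xi \setminus g(\xi)$ for each of the $\kappa_0$ many $\xi \in X \cap \kappa_1$. This contradicts $|X \cap \beta|<\kappa_0$.

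Let $\delta = \sup(X \cap \kappa_2)$. By Fact \ref{fact_Cof}, a limit point of $X$ below $\delta$ has the same $N$-cofinality as $\sup(X \cap \nu)$, for some $N$-regular $\nu \le \kappa_1$ in $X$. If $\nu \le \beta$, then $\sup(X \cap \nu)$ is less than $\beta = (\kappa_0^+)^N$ and has true cofinality less than $\kappa_0$. Its $N$-cofinality is therefore less than $\kappa_0$. The only other case is $\nu=\kappa_1$. Hence:
\begin{equation}\label{eq_OneCof}
\text{every limit point of $X$ below $\delta$ has $N$-cofinality ${<}\,\kappa_0$ or exactly $\cf^N(\zeta)$.}
\end{equation}

On the other hand $\kappa_1 = \cf(\delta) \le \cf^N(\delta)<\kappa_2$, so $\cf^N(\delta) = \kappa_1$ and $N$ is correct at $\delta$. Thus $\delta \cap \cof^N(\kappa_0)$ and $\delta \cap \cof^N(\beta)$ are both stationary in $\delta$. Each of them contains a limit point of $X$, contradicting \eqref{eq_OneCof}.
\end{proof}

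\begin{theorem}\label{thm_Three}
Let $\kappa_0,\kappa_1,\kappa_2,\kappa_3$ be consecutive regular uncountable cardinals. The structures of type $\langle\kappa_0,\kappa_1,\kappa_2,\kappa_3\rangle$ that reflect at $\kappa_1$, $\kappa_2$ and $\kappa_3$ form a nonstationary set. Hence no generic 3-huge embedding with this critical sequence preserves stationarity at $\kappa_1$, $\kappa_2$ and $\kappa_3$.
\end{theorem}
\begin{proof}
The second assertion follows from the first by Lemma \ref{lem_Translate}. Suppose the first fails. Fix $\mathfrak A$ as in Lemma \ref{lem_Shift}, and choose $X_0$ and $X_1$ from the stationary family with $\mathfrak A \in X_0$ and $\mathfrak A, X_0 \in X_1$. Let $W = H_{X_0}$. We will show that $X_1 \cap \kappa_2 \in W$. Lemma \ref{lem_Shift} then produces a $Y$ of type $\langle\kappa_1,\kappa_2,\kappa_3\rangle$ that reflects at $\kappa_2$, which contradicts Lemma \ref{lem_Adjacent}.

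Write $\alpha_l = X_l \cap \kappa_0$, so that $\omega<\alpha_0<\alpha_1$. In $W$, the ordinals $\alpha_0,\kappa_0,\kappa_1,\kappa_2$ are consecutive regular cardinals. Choose
\[
\tau \in \{\omega,\alpha_0\} \quad\text{with}\quad \tau \ne \cf^W(\alpha_1).
\]
We verify the hypotheses of Lemma \ref{lem_Solovay} for $X_1$, $W$, $\tau$ and $m=2$. Let $\delta = \sup(X_1 \cap \kappa_2)$. Since $\kappa_1 = \cf(\delta) \le \cf^W(\delta)<\kappa_2$, we have $\cf^W(\delta) = \kappa_1$. The model $W$ is correct at $\kappa_1$ and $\kappa_2$, which gives \eqref{item_Ncorrect}. Hypothesis \eqref{item_Xreflects} holds because $X_1$ reflects at $\kappa_2$.

For \eqref{item_closed}, let $\varepsilon<\delta$ be a limit point of $X_1$ outside $X_1$, and let $\gamma$ be the least ordinal of $X_1$ above $\varepsilon$. Since $X_1$ is bounded in $\gamma$, we have $\cf(\gamma) \ge \kappa_0$. So $\cf^W(\gamma)$ is $\kappa_0$ or $\kappa_1$. By Fact \ref{fact_Cof}, in the first case $\cf^W(\varepsilon) = \cf^W(\alpha_1)$, and in the second $\cf^W(\varepsilon) = \cf^W(\sup(X_1 \cap \kappa_1)) \ge \kappa_0$. In both cases $\cf^W(\varepsilon) \ne \tau$.
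\end{proof}

For proper forcing we obtain a lower bound on the gaps in the critical sequence. When $\kappa_n<\kappa_0^{+\omega}$, let $g_i$ be the number of cardinals in the interval $[\kappa_i,\kappa_{i+1})$. Thus $\kappa_{i+1} = \kappa_i^{+g_i}$.

\begin{lemma}\label{lem_Count}
Suppose $\kappa_3<\kappa_0^{+\omega}$. Let $Y$ have type $\langle\kappa_1,\kappa_2,\kappa_3\rangle$ with $\kappa_0 \in Y$, and let $X$ have type $\langle\kappa_0,\kappa_1,\kappa_2\rangle$. If $H_Y \in X$ and $X \cap \kappa_2 \in H_Y$, then $g_0+g_1 \le g_2$.
\end{lemma}
\begin{proof}
Let $N = H_Y$. The map $\sigma_Y$ sends $\kappa_0,\kappa_1,\kappa_2$ to $\kappa_0,\kappa_2,\kappa_3$. So $N$ has $g_0+g_1$ cardinals in $[\kappa_0,\kappa_1)$ and $g_2$ cardinals in $[\kappa_1,\kappa_2)$. By Observation \ref{obs_Pullback}, every cardinal $\nu<\kappa_1$ of $N$ is a cardinal of $\sigma_X^{-1}(N)$, and hence $\sigma_X(\nu)$ is a cardinal of $N$. Therefore $\sigma_X$ maps the first set of cardinals injectively into the second.
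\end{proof}

\begin{theorem}\label{thm_Gaps}
Suppose $j$ is a generic $n$-huge embedding that preserves $\omega$-stationarity, and $\kappa_n<\kappa_0^{+\omega}$. Then
\[
g_{i+2} \ge g_i+g_{i+1} \quad\text{whenever } i+3 \le n.
\]
In particular, no proper forcing adds a 3-huge embedding whose critical sequence is consecutive.
\end{theorem}
\begin{proof}
By Lemma \ref{lem_Translate} and repeated use of Corollary \ref{cor_Shift}, for each $k<n$ there are stationarily many $\omega$-reflecting structures of type $\langle\kappa_k,\dots,\kappa_n\rangle$. Choose such a structure $Y$ for $k=i+1$ with $\kappa_i \in Y$. Then choose such a structure $X$ for $k=i$ with $H_Y \in X$. By Corollary \ref{cor_Amenable} we have $X \cap \kappa_{i+2} \in H_Y$, and Lemma \ref{lem_Count} applies to $\kappa_i,\dots,\kappa_{i+3}$.
\end{proof}

\section{A Kunen inconsistency below \texorpdfstring{$\aleph_\omega$}{aleph omega}}\label{sec_Four}

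Theorem \ref{thm_Gaps} leaves room for critical sequences whose gaps grow quickly, and there is a natural candidate for such a pattern. By a theorem of Laver and Steel (see \cite{Laver}), the critical points of the algebra generated by an I3 embedding have order type $\omega$. One might try to make them into the $\aleph_n$'s. The first three gaps would then be $1,1,2$, and the later ones would be enormous \cite{Dougherty}. To exclude all patterns at once, we use $\kappa_0$ many models in place of one.

\begin{definition}
Let $\vec N = \langle N_a : a<\kappa_0\rangle$ be a sequence of models, and let $\gamma$ be a limit ordinal belonging to all of them. The \textbf{profile} of $\gamma$ is
\[
t(\gamma) = \langle \cf^{N_a}(\gamma) \ : \ a<\kappa_0\rangle.
\]
\end{definition}

The point of the next two lemmas is that they apply to every index $a<\kappa_0$, including those outside $X$.

\begin{lemma}\label{lem_Profiles}
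Let $\eta$ be an ordinal belonging to every $N_a$, and let $T$ be the set of profiles of limit ordinals below $\eta$. Suppose $X \prec H_\theta$, $\vec N \in X$, and $X \cap \kappa_0 \in \kappa_0$. Then the set
\[
\big\{ t(\sup(X \cap \gamma)) \ : \ \gamma \in X \cap \eta \text{ is a limit ordinal and } \cf(\gamma) \ne \kappa_0 \big\}
\]
has cardinality at most $|X \cap T|$.
\end{lemma}
\begin{proof}
For $\gamma$ as in the display, $t(\gamma) \in X \cap T$. So it suffices to show that if $\gamma,\gamma'$ are two such ordinals with $t(\gamma) = t(\gamma')$, then $s = \sup(X \cap \gamma)$ and $s' = \sup(X \cap \gamma')$ have the same profile.

The ordinals $\gamma$ and $\gamma'$ have the same true cofinality. If it is less than $\kappa_0$, then $s=\gamma$ and $s'=\gamma'$. Assume that it is greater than $\kappa_0$. Let $\nu_a = \cf^{N_a}(\gamma)$. Choose in $X$ a sequence $\langle c_a,c'_a : a<\kappa_0\rangle$ such that $c_a: \nu_a \to \gamma$ and $c'_a: \nu_a \to \gamma'$ are increasing cofinal maps in $N_a$. For $\xi<\gamma$, let $h_a(\xi)$ be least with $c_a(h_a(\xi)) \ge \xi$. The assumption on the cofinality ensures that for all $\xi \in X \cap \gamma$,
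\begin{equation}\label{eq_Sups}
\sup_{a<\kappa_0} c_a(h_a(\xi)) \in X \cap \gamma \quad\text{and}\quad \sup_{a<\kappa_0} c'_a(h_a(\xi)) \in X \cap \gamma'.
\end{equation}

Fix any $a<\kappa_0$, and consider the ordinals $J = \{i : c_a(i)<s\}$ and $J' = \{i : c'_a(i)<s'\}$. By the first half of \eqref{eq_Sups}, $c_a[J]$ is cofinal in $s$. If $i \in J$, then $i \le h_a(\xi)$ for some $\xi \in X \cap \gamma$, so $i \in J'$ by the second half. By symmetry $J=J'$ and $c'_a[J]$ is cofinal in $s'$. Hence $\cf^{N_a}(s) = \cf^{N_a}(J) = \cf^{N_a}(s')$.
\end{proof}

\begin{lemma}\label{lem_SupCof}
Suppose $\kappa_2<\kappa_0^{+\omega}$ and each $N_a$ is $\omega$-correct up to $\kappa_2$. Let $X$ be $\omega$-reflecting of type $\langle\kappa_0,\kappa_1,\kappa_2\rangle$ with $\vec N \in X$. Then $\delta = \sup(X \cap \kappa_2)$ has cofinality $\kappa_1$ in every $N_a$.
\end{lemma}
\begin{proof}
Let $A$ be the union of all $s \in X$ with $s \subseteq \kappa_2$ and $|s| \le \kappa_0$. We claim that
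\begin{equation}\label{eq_SmallA}
|A \cap \eta|<\kappa_1 \quad\text{for all } \eta<\delta.
\end{equation}
We may assume that $\kappa_0 \le \eta \in X$. Since $|\eta|<\kappa_0^{+\omega}$, there is a $\subseteq$-cofinal family $\mathcal C \subseteq [\eta]^{\le\kappa_0}$ of size at most $|\eta|$, and we can take $\mathcal C \in X$. Then $A \cap \eta \subseteq \bigcup(X \cap \mathcal C)$, and this union has size at most $|X \cap \eta| \cdot \kappa_0<\kappa_1$.

Choose in $X$ a sequence $\langle \ell^a : a<\kappa_0\rangle$, where $\ell^a \in N_a$ assigns a cofinal map $\ell^a_\gamma: \omega \to \gamma$ to each $\gamma \in \kappa_2 \cap \cof(\omega)$. If $\gamma \in X$, then $\{\ell^a_\gamma(k) : a<\kappa_0,\ k<\omega\}$ belongs to $X$, and is therefore a subset of $A$.

Fix $a<\kappa_0$, and let
\[
B = \big\{ \xi<\delta \ : \ \text{for some $k$, the set } \{\gamma<\delta : \ell^a_\gamma(k) = \xi\} \text{ is stationary in } \delta \big\}.
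\]
By $\omega$-correctness, $B \in N_a$. By Fact \ref{fact_Closed}, $X$ contains all but nonstationarily many points of $\delta \cap \cof(\omega)$. Hence $B \subseteq A$.

We show that $B$ is cofinal in $\delta$. Given $\eta<\delta$, there are $k<\omega$ and a stationary $S \subseteq X \cap \delta \cap \cof(\omega)$ on which $\ell^a_\gamma(k)>\eta$. The function $\gamma \mapsto \ell^a_\gamma(k)$ is regressive, so it is bounded below $\delta$ on a stationary subset of $S$. By \eqref{eq_SmallA} it takes fewer than $\kappa_1 = \cf(\delta)$ values there. So it is constant on a stationary set, and the constant value is a member of $B$ above $\eta$.

Thus $B \in N_a$ is cofinal in $\delta$, and by \eqref{eq_SmallA} its order type is $\kappa_1$.
\end{proof}

\begin{theorem}\label{thm_Four}
Suppose $\kappa_4<\kappa_0^{+\omega}$. The $\omega$-reflecting structures of type $\langle\kappa_0,\dots,\kappa_4\rangle$ that reflect at $\kappa_1$, $\kappa_2$ and $\kappa_3$ form a nonstationary set. Hence no generic 4-huge embedding with this critical sequence preserves both $\omega$-stationarity and stationarity at $\kappa_1$, $\kappa_2$ and $\kappa_3$.
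\end{theorem}
\begin{proof}
By Lemma \ref{lem_Translate} it suffices to prove the first assertion, so suppose it fails. Write $\kappa_1 = \rho^+$; then $\rho$ is regular and $\rho \ge \kappa_0$. Using Corollary \ref{cor_Shift}, recursively choose $\omega$-reflecting structures $Y_a$, $a<\kappa_0$, of type $\langle\kappa_1,\dots,\kappa_4\rangle$ that reflect at $\kappa_2$ and $\kappa_3$. Write $N_a = H_{Y_a}$, $\sigma_a = \sigma_{Y_a}$ and $\beta_a = Y_a \cap \kappa_1$, and make the choices so that
\[
\langle N_b \ : \ b<a\rangle \in Y_a.
\]
Each $N_a$ is $\omega$-correct up to $\kappa_3$ and correct at $\kappa_1$ and $\kappa_2$. Also $\rho+1 \subseteq Y_a$ and $\beta_a = (\rho^+)^{N_a}$. For $b<a$ we have $N_b \in Y_a$, and hence $\beta_b<\beta_a$. Put
\[
K_{b,a} = \sigma_a^{-1}(N_b).
\]

\begin{claim}\label{clm_Common}
Let $b<a<\kappa_0$, let $\gamma<\kappa_2$ be a limit ordinal, and let $\nu$ be its cofinality in $K_{b,a}$. Then $\cf^{N_c}(\gamma) = |\nu|^{N_c}$ for both $c \in \{a,b\}$.
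\end{claim}
\begin{proof}
Let $K = K_{b,a}$. Clearly $K \subseteq N_a$. By Corollary \ref{cor_Amenable} we have $Y_a \cap \kappa_3 \in N_b$, so by Observation \ref{obs_Pullback} all subsets of $\kappa_2 \times \kappa_2$ in $K$ belong to $N_b$ as well. In particular $\cf^{N_c}(\gamma) = \cf^{N_c}(\nu) \le |\nu|^{N_c}$.

For the other inequality we may assume $\nu>\omega$. By elementarity of $\sigma_a$, the model $N_a$ believes that $K$ is $\omega$-correct up to $\kappa_2$. Since $N_a$ is itself $\omega$-correct up to $\kappa_2$, so is $K$. Hence $K$ has a function $f: \nu \cap \cof(\omega) \to \nu$ all of whose fibers are really stationary in $\nu$. This function belongs to $N_c$ and maps every club of $\nu$ onto $\nu$. Therefore $|\nu|^{N_c} \le \cf^{N_c}(\nu)$.
\end{proof}

Both cofinalities in Claim \ref{clm_Common} are at most $\nu$. So for all $a,b<\kappa_0$, in either order, and all limit $\gamma<\kappa_2$:
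\begin{equation}\label{eq_Compare}
\text{if $\mu$ is a cardinal of $N_b$ and $\mu \le \cf^{N_a}(\gamma)$, then $\mu \le \cf^{N_b}(\gamma)$.}
\end{equation}
Let $T$ be the set of profiles of limit ordinals below $\kappa_2$.

\begin{claim}\label{clm_Few}
$|T| \le \kappa_0$.
\end{claim}
\begin{proof}
Let $E$ be the set of ordinals below $\kappa_2$ that are cardinals in some $N_a$. There are at most $\kappa_0$ cardinals below $\kappa_3 = \sigma_a(\kappa_2)$, so $|E| \le \kappa_0$. To a limit $\gamma<\kappa_2$ associate
\[
I(\gamma) = \{ \mu \in E \ : \ \mu \le \cf^{N_a}(\gamma) \text{ for some } a<\kappa_0 \}.
\]
By \eqref{eq_Compare}, $\cf^{N_b}(\gamma)$ is the largest cardinal of $N_b$ in $I(\gamma)$. So $I(\gamma)$ determines $t(\gamma)$. But $I(\gamma)$ is an initial segment of $E$, and there are at most $\kappa_0$ of these.
\end{proof}

\begin{claim}\label{clm_Many}
For every club $C \subseteq \kappa_1$, the members of $C \cap \cof(\rho)$ have $\kappa_0$ many different profiles.
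\end{claim}
\begin{proof}
Fix $a<\kappa_0$. Since $N_a$ is correct at $\kappa_2$, the set $\kappa_2 \cap \cof^{N_a}(\beta_a)$ is stationary. It belongs to $Y_{a+1}$, which reflects at $\kappa_2$. As $\sigma_{a+1}$ fixes $\beta_a$, it follows that $\kappa_1 \cap \cof^{K_{a,a+1}}(\beta_a)$ is stationary. Pick $\gamma_a \in C$ from this set. By Claim \ref{clm_Common},
\[
\cf^{N_a}(\gamma_a) = \beta_a \quad\text{and}\quad \cf^{N_{a+1}}(\gamma_a) = |\beta_a|^{N_{a+1}} = \rho.
\]
In particular $\cf(\gamma_a) = \rho$. By \eqref{eq_Compare}, $\cf^{N_b}(\gamma_a) \ge \beta_b>\rho$ for all $b \le a$. So $a+1$ is the first coordinate at which $t(\gamma_a)$ takes the value $\rho$, and the profiles $t(\gamma_a)$ are pairwise distinct.
\end{proof}

Now choose an $\omega$-reflecting $X$ of type $\langle\kappa_0,\dots,\kappa_4\rangle$ with $\vec N, T \in X$, and let $\delta = \sup(X \cap \kappa_2)$. By Claim \ref{clm_Few}, $|X \cap T|<\kappa_0$. By Lemma \ref{lem_SupCof}, each $N_a$ contains an increasing continuous cofinal map $d_a: \kappa_1 \to \delta$. Since $\kappa_0<\kappa_1$, there is a club $C \subseteq \kappa_1$ of limit ordinals such that
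\[
d_a(\eta) = \sup\sigma_X[\eta] = \sup\big(X \cap \sigma_X(\eta)\big) \quad\text{for all } \eta \in C \text{ and } a<\kappa_0.
\]
For $\eta \in C$, the maps $d_a \restriction \eta$ show that $\eta$ and $\sup(X \cap \sigma_X(\eta))$ have the same profile. If moreover $\cf(\eta) = \rho$, then $\cf^{H_X}(\eta) \ge \kappa_0$, and so $\cf(\sigma_X(\eta)) \ge \kappa_1$. By Lemma \ref{lem_Profiles}, the members of $C \cap \cof(\rho)$ have fewer than $\kappa_0$ profiles. This contradicts Claim \ref{clm_Many}.
\end{proof}

An \textbf{I3 tower} of height $\aleph_\omega$, in the sense of \cite{Cox}, is a tower of normal ideals of that height which forces the critical sequence of its generic ultrapower to be cofinal in $\aleph_\omega^V$. A generic ultrapower by a normal tower is wellfounded below the height, and contains $j[\kappa]$ for every $\kappa$ below the height. So these embeddings are $n$-huge for all $n$.

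Dimonte's generic I0 at $\aleph_\omega$ \cite{Dimonte} includes GCH below $\aleph_\omega$. It provides, in an extension $V[G]$ with the same $\aleph_\omega$, a nontrivial elementary embedding from $H_{\aleph_\omega}^V$ into $H_{\aleph_\omega}^{V[G]}$. This embedding is also $n$-huge for all $n$. Theorems \ref{thm_Three}, \ref{thm_Gaps} and \ref{thm_Four} therefore give:

\begin{corollary}\label{cor_Towers}
Suppose $\mathbb P$ is the forcing associated with an I3 tower of height $\aleph_\omega$, or witnesses generic I0 at $\aleph_\omega$. Let $\langle\kappa_i : i<\omega\rangle$ be the critical sequence of the resulting embedding in $V[G]$.
\begin{enumerate}
 \item If $\mathbb P$ is proper, or if $\kappa_0,\dots,\kappa_3$ are consecutive in $V$, then some stationary subset of $\kappa_1$, $\kappa_2$ or $\kappa_3$ becomes nonstationary in $V[G]$.
 \item If $\mathbb P$ is proper, then the gaps $g_i$ grow at least as fast as the Fibonacci numbers.
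\end{enumerate}
\end{corollary}

\section{Lifting embeddings from a ground model}\label{sec_Lifting}

We used stationary sets to place the ordinals of a structure inside other models. For a lifted embedding this happens automatically, because those ordinals form a set in the ground model. Accordingly, this section assumes nothing about preservation of stationarity. Here $V$ is the collapsed universe and $V_0 \subseteq V$ is an inner model of ZFC. We write $R_i$ for the rank initial segment of $V_0$ of height $\kappa_i$. Cardinals and the numbers $g_i$ are computed in $V$.

\begin{definition}
A generic $n$-huge embedding $j$ is a \textbf{lift from $\boldsymbol{V_0}$} iff $\kappa_0,\dots,\kappa_n$ are inaccessible in $V_0$, $j \restriction \kappa_n \in V_0$, and $j(R_i) = R_{i+1}$ for all $i<n$.
\end{definition}

Suppose $j_0$ is an $n$-huge embedding of $V_0$, and $j: V \to M$ is a generic elementary embedding that extends $j_0$, with $M$ transitive. Then $j[\kappa_n]$ belongs to $j_0(\wp(\kappa_n)^{V_0}) \in M$, so $j$ is $n$-huge, and it is a lift from $V_0$. Likewise, suppose $j_0$ is an I3 embedding of $V_0$ with critical supremum $\lambda$, and $\lambda$ is a strong limit cardinal in $V$. Then every extension of $j_0$ to an elementary $j: H_\lambda \to M$, with $M$ transitive, is an $n$-huge lift from $V_0$ for all $n$.

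\begin{definition}
A structure $X$ of type $\vec\kappa$ is \textbf{anchored} iff $X \cap \kappa_{n-1} \in R_{n-1}$, and for all $i<n$ we have $R_i \in H_X$ and $\sigma_X(R_i) = R_{i+1}$.
\end{definition}

\begin{lemma}\label{lem_Anchored}
Suppose $n \ge 2$ and some generic $n$-huge embedding with critical sequence $\vec\kappa$ is a lift from $V_0$. Then:
\begin{enumerate}
 \item there are stationarily many anchored structures of type $\vec\kappa$;
 \item there are stationarily many $Y$ of type $\langle\kappa_1,\dots,\kappa_n\rangle$ with $R_{n-1} \in H_Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|R_n| = \kappa_n$, we can include $R_0,\dots,R_n$ in the set $Q$ from the proof of Lemma \ref{lem_Translate}. Then
\[
j[Q] \cap j(\kappa_{n-1}) = j[\kappa_{n-1}] \in R_n = j(R_{n-1}).
\]
The inverse of the collapse of $j[Q]$ is $j \restriction Q$, which sends $j(R_i) = R_{i+1}$ to $j(R_{i+1})$. So in $M$, the structure $j[Q]$ is anchored with respect to $j(R_0),\dots,j(R_n)$. This proves (1).

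For (2), let $\mathfrak A$ be as in Lemma \ref{lem_Shift}, with $R_n$ definable in it. Choose anchored $X_0$ and $X_1$ with $\mathfrak A \in X_0$ and $\mathfrak A, X_0 \in X_1$. Then $X_1 \cap \kappa_{n-1} \in R_{n-1} \subseteq H_{X_0}$, so that lemma applies. By its part \eqref{item_ShiftRank},
\[
\sigma_Y^{-1}(R_n) = \sigma_0\big(\sigma_1^{-1}(R_{n-1})\big) = \sigma_0(R_{n-2}) = R_{n-1}. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm_NoLiftThree}
If a generic 3-huge embedding is a lift from $V_0$ and $\kappa_3<\kappa_0^{+\omega}$, then $g_2 \ge g_0+g_1$. In particular, a 3-huge embedding never lifts to an extension in which its critical sequence is consecutive.
\end{theorem}
\begin{proof}
By Lemma \ref{lem_Anchored}, choose $Y$ of type $\langle\kappa_1,\kappa_2,\kappa_3\rangle$ with $\kappa_0 \in Y$ and $R_2 \in H_Y$. Then choose an anchored $X$ with $H_Y \in X$. We have $X \cap \kappa_2 \in R_2 \subseteq H_Y$, so Lemma \ref{lem_Count} applies.
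\end{proof}

With a few more degrees of hugeness we can exclude every pattern of gaps. We use the following standard way to compose structures. If $X \prec H_\theta$ and $X \in X' \prec H_{\theta'}$, then $X \cap X' \prec H_\theta$, and $\sigma_X$ maps $H_X \cap X'$ onto $X \cap X'$. Consequently
\begin{equation}\label{eq_Compose}
H_{X \cap X'} = \sigma_{X'}^{-1}(H_X) \quad\text{and}\quad \sigma_{X \cap X'} = \sigma_X \circ \big(\sigma_{X'} \restriction H_{X \cap X'}\big).
\end{equation}

\begin{theorem}\label{thm_NoLift}
Let $m \ge 1$ and $n = m+3$. Suppose $2^{\kappa_0}<\kappa_m$, and there are at most $2^{\kappa_0}$ cardinals below $\kappa_n$. Then no generic $n$-huge embedding with critical sequence $\vec\kappa$ is a lift from $V_0$.
\end{theorem}
\begin{proof}
Suppose there is one. By Lemma \ref{lem_Anchored}, choose structures $Y_a$, $a<\kappa_0$, of type $\langle\kappa_1,\dots,\kappa_n\rangle$ such that $R_{n-1} \in N_a := H_{Y_a}$ and the ordinals $\beta_a = Y_a \cap \kappa_1$ are strictly increasing. If $b<a$, then
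\[
\cf^{N_a}(\beta_b)<\beta_a = \cf^{N_a}(\beta_a).
\]
So the profiles $t(\beta_a)$, $a<\kappa_0$, are pairwise distinct. Let $T$ be the set of profiles of limit ordinals below $\kappa_{n-1}$. Each $N_a$ has at most $2^{\kappa_0}$ cardinals below $\kappa_{n-1}$, and hence $|T| \le 2^{\kappa_0}<\kappa_m$.

Choose anchored structures $X_0,\dots,X_m$ of type $\vec\kappa$ such that $\vec N$, $T$ and $X_0,\dots,X_{l-1}$ belong to $X_l$. Let
\[
Z = X_1 \cap \dots \cap X_m \quad\text{and}\quad Z' = X_0 \cap Z.
\]
By \eqref{eq_Compose}, $\sigma_Z$ is a restriction of $\sigma_{X_1} \circ \dots \circ \sigma_{X_m}$, and $\sigma_{Z'}$ is a restriction of $\sigma_{X_0} \circ \sigma_Z$. Let $U$ be either $Z$ or $Z'$. Then $\vec N, T \in U$ and $U \cap \kappa_0 \in \kappa_0$, and
\[
\kappa_m \le \sigma_U(\kappa_0)<\sigma_U(\kappa_1) \le \kappa_{m+2} = \kappa_{n-1}.
\]
Since $|T|<\kappa_m$, it follows that $|U \cap T|<\kappa_0$.

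Each $\sigma_{X_l} \restriction \kappa_{n-2}$ enumerates $X_l \cap \kappa_{n-1}$, and so belongs to $V_0$. Hence $\sigma_U \restriction \kappa_1$ belongs to $R_{n-1}$, and therefore to every $N_b$. Thus
\[
t(\beta_a) = t\big(\sup\sigma_U[\beta_a]\big) = t\big(\sup(U \cap \sigma_U(\beta_a))\big) \quad\text{for all } a<\kappa_0.
\]
These profiles are distinct, so Lemma \ref{lem_Profiles} implies that $\cf(\sigma_U(\beta_a)) = \kappa_0$ for all but fewer than $\kappa_0$ many $a$.

Fix an $a$ for which this holds with both $U=Z$ and $U=Z'$. By elementarity,
\[
\cf^{H_{Z'}}(\beta_a) = Z' \cap \kappa_0 \quad\text{and}\quad \cf^{H_Z}(\beta_a) = Z \cap \kappa_0.
\]
Since $X_0 \in Z$, we have $Z' \cap \kappa_0 = X_0 \cap \kappa_0<Z \cap \kappa_0$. But $H_{Z'} \subseteq H_Z$ by \eqref{eq_Compose}, so $\beta_a$ cannot have smaller cofinality in $H_{Z'}$ than in $H_Z$. This is a contradiction.
\end{proof}

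For example, a 5-huge embedding cannot be lifted to a model of GCH in which $\kappa_5<\aleph_\omega$. For rank-into-rank embeddings we get the following.

\begin{corollary}\label{cor_NoLiftI3}
Let $j_0$ be an I3 embedding of $V_0$ with critical supremum $\lambda$, and suppose $\lambda$ is a strong limit cardinal in $V$. If $j_0$ extends generically to an elementary embedding $j: H_\lambda \to M$ with $M$ transitive, then $\lambda = \aleph_\lambda$ in $V$.
\end{corollary}
\begin{proof}
Let $\eta_n$ be the order type of the set of infinite cardinals below $\kappa_n$. All bounded subsets of $\lambda$ from $V$ belong to $M$, so the cardinals of $M$ below $\lambda$ are cardinals of $V$. Hence $j(\eta_n) \le \eta_{n+1}$ for all $n$. Choose $m$ with $2^{\kappa_0}<\kappa_m$. By Theorem \ref{thm_NoLift}, $\eta_{m+3} \ge \kappa_0$. By induction, $\eta_{m+3+k} \ge \kappa_k$ for all $k<\omega$. So there are $\lambda$ many cardinals below $\lambda$.
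\end{proof}

In particular, an embedding that witnesses generic I0 at $\aleph_\omega$ never extends a rank-into-rank embedding of a ground model.

\section{Questions}\label{sec_Questions}

In the proof of Theorem \ref{thm_Four}, stationary sets of points of uncountable cofinality are needed only for Claim \ref{clm_Many}. We do not know whether they can be avoided. If they can, then the $\omega$-closed version of Dimonte's axiom is inconsistent.

\begin{question}
Can a proper forcing add an embedding that is $n$-huge for all $n$, with critical sequence below $\aleph_\omega$?
\end{question}

The smallest pattern permitted by Theorems \ref{thm_Gaps} and \ref{thm_NoLiftThree} is $(g_0,g_1,g_2) = (1,1,2)$. This is also the pattern of the first critical points in the algebra generated by an I3 embedding.

\begin{question}
Can a 3-huge embedding be lifted to an extension in which its critical sequence is $\aleph_1,\aleph_2,\aleph_3,\aleph_5$?
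\end{question}

Finally, we ask whether the conclusion of Corollary \ref{cor_NoLiftI3} can be improved.

\begin{question}
Can an I3 embedding be lifted to a model of GCH in which its critical supremum is the least fixed point of the $\aleph$ function?
\end{question}

\end{document}
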